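# The two-dimensional flow outside a rotating cylinder is stable at every Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Taylor–Couette flow in the exterior of a disk, with the no-slip boundary condition, is nonlinearly asymptotically stable in $L^2$ at every Reynolds number. At high Reynolds number, the admissible size of the perturbation is at worst polynomially small. The main step shows that a certain integral of a Bessel function of complex order has no zero in the closed right half-plane. The proof uses no computer calculation.

## 1. Introduction

Let $\Omega=\{x\in\mathbb R^2:|x|>1\}$ and $U=x^\perp/|x|^2$. The field $\alpha U$ is a steady Navier–Stokes flow of viscosity $1$ outside a disk rotating with angular velocity $\alpha$. Its Reynolds number is $|\alpha|$. A perturbation $v$ vanishing on $\partial\Omega$ solves
$$
\partial_tv+\mathcal Av=-\mathbb P\operatorname{div}(v\otimes v),\qquad 
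\mathcal Av=\mathbb P(-\Delta v+\alpha U^\perp\operatorname{rot}v), \tag{1}
$$
where $\mathbb P$ is the projection onto $L^2_\sigma(\Omega)$.

**Previous results.**

- With the no-slip condition, Maekawa [M] proved local $L^2$ stability for sufficiently small $|\alpha|$. Higaki extended this to nearly circular obstacles [H1] and to suction [H2], again for small $|\alpha|$. For large $|\alpha|$, the paper [GHM] treats the stationary problem.
- At high Reynolds number, Li, Zhang and Zhang proved linear enhanced dissipation [LZZ1] and nonlinear stability with threshold exponent $1/2$ in weighted spaces [LZZ2]. They replace no-slip by the Navier condition $\operatorname{rot}v=0$. Under that condition the enstrophy decreases, so unstable eigenvalues are excluded from the outset.

With no-slip the wall creates vorticity, and this argument is lost. For plane Couette flow, stability at all Reynolds numbers is Romanov's theorem [R]. To my knowledge, stability of the exterior no-slip flow was known only for small $|\alpha|$. We remove this restriction.

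**Theorem 1.** For every $\alpha\in\mathbb R$ there are $C_\alpha,\varepsilon_\alpha>0$ with the following properties.

(a) The semigroup $e^{-t\mathcal A}$ is bounded and analytic on $L^2_\sigma(\Omega)$, and
$$\|e^{-t\mathcal A}f\|_2+t^{1/2}\|\nabla e^{-t\mathcal A}f\|_2\le C_\alpha\|f\|_2 .$$

(b) If $v_0\in L^2_\sigma$ and $\|v_0\|_2\le\varepsilon_\alpha$, then (1) has a global mild solution $v\in C([0,\infty);L^2_\sigma)$ with $v(0)=v_0$. It satisfies
$$\|v(t)\|_2+t^{1/4}\|v(t)\|_4\le C_\alpha\|v_0\|_2,$$
and the left side tends to $0$ as $t\to\infty$.

(c) There is an absolute constant $N$ such that, for $|\alpha|\ge7$, one can take $C_\alpha=\varepsilon_\alpha^{-1}=|\alpha|^N$.

The theorem covers every exterior Taylor–Couette flow $(Ar+B/r)e_\theta$ at every viscosity $\nu>0$. In the frame rotating at rate $A$, the terms containing $A$ reduce to the gradient $2Av^\perp$, and rescaling gives (1) with $\alpha=B/\nu$. In particular, the no-slip problem has a finite transition threshold exponent. We do not determine the optimal exponent.

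The spectral content is the following. For an integer $n\ge1$ and $\gamma>0$, put
$$
\mu=\sqrt{n^2+i\gamma},\qquad k_\lambda(r)=\frac{K_\mu(\sqrt\lambda\,r)}{K_\mu(\sqrt\lambda)},\qquad 
F(\lambda)=\int_1^\infty r^{1-n}k_\lambda(r)\,dr .
$$
The denominator is nonzero for $\operatorname{Re}\lambda\ge0$, by the energy identity for Bessel's equation. Up to normalization, $F$ is the function used in [M] to characterize the eigenvalues.

**Theorem 2.** For all $n\ge1$ and $\gamma>0$, we have $F(\lambda)\neq0$ whenever $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$.

To prove this, we first show that the vorticity of a neutral mode must turn through an angle greater than $\pi$ between the critical layer and the wall. This places the wall far enough from the critical layer for a Liouville–Green approximation with explicit errors. A zero of $F$ then imposes conditions on both a modulus and a phase, and the two are incompatible.

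Besides standard functional analysis and the power series of Bessel functions, we use three results.

- **[M]**, see also [H2, Theorem 1.1]: for small $|\alpha|$, the semigroup $e^{-t\mathcal A}$ is bounded on $L^2_\sigma$.
- **[DLMF, 10.43.19]**: for $\operatorname{Re}w>|\operatorname{Re}\mu|$,
$$\int_0^\infty z^{w-1}K_\mu(z)\,dz=2^{w-2}\,\Gamma(\tfrac{w+\mu}2)\,\Gamma(\tfrac{w-\mu}2).$$
- **[DLMF, §5.11(ii)]**: $\Gamma(z)=\sqrt{2\pi}\,z^{z-1/2}e^{-z+\mathcal S(z)}$, with $|\mathcal S(z)|\le 1/(9|z|)$ for $|\arg z|\le\pi/3$.

Powers and logarithms are principal unless stated otherwise.

## 2. There are no neutral modes

Throughout this section $\lambda\in i\mathbb R\setminus\{0\}$.

### 2.1. The phase of the vorticity

Write $|\lambda|=\gamma e^{-2S}$ and $r=e^{S-s}$. The fluid occupies $s<S$, but we consider $\omega(s)=K_\mu(\sqrt\lambda e^{S-s})$ for all real $s$. It decays superexponentially as $s\to-\infty$ and solves
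$$\omega''=(n^2+iV)\omega,\qquad V=\gamma(1\pm e^{-2s}),$$
where the sign is that of $\operatorname{Im}\lambda$. Put
$$c=n-2,\qquad g=e^{cs},\qquad G(s)=\int_{-\infty}^s g\omega,\qquad\text{so that}\quad F(\lambda)=\frac{G(S)}{g(S)\omega(S)}.$$

Since $\operatorname{Re}(\bar\omega\omega')=\int_{-\infty}^s(|\omega'|^2+n^2|\omega|^2)>0$, we may write $\omega=\rho e^{i\theta}$ and $m=\omega'/\omega=a+ib$. From $\rho''=(n^2+b^2)\rho$ and the imaginary part of the equation,
$$a\ge n,\qquad b'=V-2ab,\qquad J:=b\rho^2=\int_{-\infty}^sV\rho^2. \tag{2}$$

**Lemma 1.** If $\operatorname{Im}\lambda>0$ or $S\le0$, then
$$n\rho(S)|G(S)|\ge\int_{-\infty}^S\sinh(n(S-s))\,g|J|\,ds>0.$$
If $\operatorname{Im}\lambda<0$, then at $s=0$ we have
$$\operatorname{Im}(\bar G\omega)<0,\qquad \operatorname{Im}\big(\bar G(\omega'+n\omega)\big)<0. \tag{3}$$

*Proof.* The function $B=\operatorname{Im}(\bar G\omega)$ satisfies $B'=\operatorname{Im}(\bar G\omega')$ and
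$$B''-n^2B=gJ+\frac{V}{2g}(|G|^2)'.$$
Hence, if $w''=n^2w$,
$$(wB'-w'B)(s_1)=\int_{-\infty}^{s_1}wgJ+\int_{-\infty}^{s_1}\frac{wV}{2g}(|G|^2)'.$$
Take $w=\sinh(n(s_1-s))$ or $w=e^{-ns}$. In both cases $w/g$ is nonnegative and nonincreasing on $(-\infty,s_1)$.

If $\operatorname{Im}\lambda>0$ or $s_1\le0$, then $V$ has one sign on this interval and $|V|$ decreases. The first integral has the sign of $V$ by (2). So does the second, after an integration by parts. Choosing $s_1=S$ or $s_1=0$ gives the claims. ∎

For the rest of the section, $V=\gamma(1-e^{-2s})$ and $S>0$. Thus $V$ is increasing and concave, and the critical layer is at $s=0$. Write $V_S=V(S)$. By (2), $b$ changes sign exactly once, from negative to positive, at some $s_*>0$.

**Lemma 2.** At least one of the following holds.

(A) There are $s_0\in[0,S)$ and $\beta\in\mathbb R$ such that $y=\operatorname{Im}(e^{-i\beta}\omega)\ge0$ on $[s_0,S]$ and
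$$|G(S)|\ge\tfrac18\int_{s_0}^Sgy>0.$$
Moreover, either $s_0=0$ or $\theta(S)-\theta(s_0)=\pi$.

(B) $S>s_*$, and
$$V_S(S\coth S-1)\ge2\pi,\qquad \int_{s_*}^S\sqrt V\ge\sqrt{2\pi},\qquad V_S\ge12n(n-1). \tag{4}$$

*Proof.* Let $\tilde\theta=\theta+\arg(m+n)$, which is an argument of $\omega'+n\omega$. For $s>0$,
$$\tilde\theta'=V\operatorname{Re}\frac1{m+n}>0.$$
On $[0,s_*]$, therefore, $\theta$ decreases and $\tilde\theta$ increases to the common value $\theta_*=\theta(s_*)$. Also $0<\theta(0)-\tilde\theta(0)<\pi/2$.

By (3), $G(0)$ has an argument in $(\theta(0),\tilde\theta(0)+\pi)$. Hence $\operatorname{Im}(e^{-i\theta_*}G(0))>0$. If $\theta(S)\le\theta_*+\pi$, then (A) holds with $s_0=0$ and $\beta=\theta_*$.

Otherwise $S>s_*$. Since $b'\le V-2b$ after $s_*$,
$$\pi<\int_{s_*}^Sb\le\int_{s_*}^SV(s)\frac{1-e^{-2(S-s)}}2\,ds .$$
The last integral, extended to $[0,S]$, equals $\frac12V_S(S\coth S-1)$. It is also at most $\int_{s_*}^S(S-s)V\le\frac12(\int_{s_*}^S\sqrt V)^2$. This proves the first two inequalities in (4).

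Suppose the third fails. Then $n\ge2$, and by (2) we have $0\le b\le V_S/(2n)\le6(n-1)$ on $[s_*,S]$. Choose $s_0\in(s_*,S)$ with $\theta(S)-\theta(s_0)=\pi$, and let $\beta=\theta(s_0)$. Put $H=(g\rho)(s_0)/(6n-6)$. Since $(\log g\rho)'\ge2(n-1)$,
$$|G(s_0)|\le3H,\qquad \int_{s_0}^Sgy\ge H\int_0^\pi e^{x/3}\sin x\,dx>3.46H .$$
This gives (A). ∎

It remains to show that $G(S)\ne0$ in case (B).

### 2.2. An exact decomposition

Let $z_0=\sqrt\gamma\,e^{-i\pi/4}$, so that $\omega=K_\mu(z_0e^{-s})$, and let $\mu_\pm=(\mu\pm c)/2$. Split the Mellin integral at $z_0e^{-s}$, integrate the power series of $K_\mu$ termwise, and continue analytically to $w=-c$. There is no pole because $\mu$ is not real. We obtain
$$G=Z+W,\qquad Z=\tfrac14(z_0/2)^c\,\Gamma(\mu_-)\Gamma(-\mu_+), \tag{5}$$
where $W$ is the primitive of $g\omega$ that is a series in the exponentials $e^{(c\pm\mu-2j)s}$, $j\ge0$, with no constant term.

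**Lemma 3.** In case (B), if $n=1$ and $\gamma\le4\sqrt3$, then $G(S)\ne0$.

*Proof.* Write $\mu=p+iq=1+\epsilon$. Then $p^2=1+q^2$, $1<p\le2$, and $\operatorname{Re}(1/\epsilon)=1/(2p)$.

The first inequality in (4) forces $S\ge1.8$. Therefore $z=z_0e^{-S}$ and $X=z^2/4$ satisfy
$$|X|\le e^{-3},\qquad |X/\epsilon|=\tfrac14|\mu+1|e^{-2S}\le0.024 .$$
Insert $K_\mu=\pi(I_{-\mu}-I_\mu)/(2\sin\pi\mu)$ in (5). The equation $G(S)=0$ becomes
$$(z/2)^\epsilon\,\Gamma(1-\epsilon)\cos(\pi\epsilon/2)=1+A_1-A_2, \tag{6}$$
where
$$A_1=\sum_{j\ge1}\frac{\Gamma(1-\epsilon)X^j}{j!\,\Gamma(j-\epsilon)(2j-\epsilon)},\qquad 
A_2=\sum_{j\ge0}\frac{\Gamma(1-\epsilon)X^{j+1+\epsilon}}{j!\,\Gamma(j+2+\epsilon)(2j+2+\epsilon)}.$$

We have $|j-\epsilon|\ge1$ for all $j\ge1$. Since $|\Gamma(x+iq)|$ increases for $x\ge2$, it follows that $|\Gamma(1-\epsilon)|\le|\Gamma(3-\epsilon)|\le|\Gamma(3+\epsilon)|$. Also
$$|X^\epsilon|\le e^{3-3p+\pi q/2}\le e^{3-\sqrt{9-\pi^2/4}}<1.6 .$$
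Thus $|A_1-A_2|\le2.6|X|e^{|X|}$, and so $|\log(1+A_1-A_2)|\le3|X|$.

Let $L(\epsilon)$ be the logarithm of $\Gamma(1-\epsilon)\cos(\pi\epsilon/2)$, continued along the segment from $L(0)=0$. The product formulas for $\Gamma$ and $\cos$ give
$$\operatorname{Im}\frac{L(\epsilon)}\epsilon=\int_0^1tq\sum_{j\ge1}(-1)^jd_j\,dt,\qquad d_j=|j-(-1)^jt\epsilon|^{-2}.$$
Since $d_{2j+1}\le d_{2j}$ and $d_{2j+2}\le d_{2j-1}$, the sum lies between $-d_1$ and $d_2$. Both $d_1$ and $d_2$ are at most $(1+t^2q^2)^{-1}$. Hence $|\operatorname{Im}(L/\epsilon)|\le1/2$.

Take logarithms in (6), divide by $\epsilon$, and take imaginary parts. For some integer $k$,
$$\left|\frac\pi4+\frac{\pi k}p\right|\le0.5+0.072 .$$
Because $p\le2$, the left side is at least $\pi/4$. This is a contradiction. ∎

### 2.3. The remaining parameters

**Lemma 4.** In case (B), if $n\ge2$ or $\gamma\ge4\sqrt3$, then $|F(\lambda)|\ge c_0V_S^{-1/2}$ for an absolute constant $c_0>0$.

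*Proof.* Put $\sigma=V_SS^2$. Since $S\coth S-1\le S^2/3$, (4) gives
$$\sigma\ge6\pi,\qquad V_S\ge6n^2,\qquad\text{and}\quad V_S\ge6.7\ \text{ if }n=1. \tag{7}$$
For the last bound, use (4) when $S\le1.8$, and $V_S\ge4\sqrt3(1-e^{-3.6})$ otherwise.

Let $\kappa=\sqrt{n^2+iV}$, and now write $\kappa_S=\kappa(S)=p+iq$. Then $40^\circ\le\arg\kappa_S\le45^\circ$.

**Step 1: approximation of $\omega$.** Set
$$\xi=\omega'+\kappa\omega,\qquad \zeta=\frac{m-\kappa}{m+\kappa}.$$
Direct differentiation gives
$$\zeta'=-2\kappa\zeta-\frac{\kappa'}{2\kappa}(1-\zeta^2),\qquad 
\frac{(\xi\kappa^{-1/2})'}{\xi\kappa^{-1/2}}=\kappa-\frac{\kappa'}{2\kappa}\zeta. \tag{8}$$
By concavity, $|\kappa'/(2\kappa)|\le V'/(4V)\le1/(4s)$.

For $s\ge s_1:=\max(s_*,S/3)$, the number $m$ lies in the first quadrant and $V\ge2n^2$. So $|\arg(m/\kappa)|\le\pi/3$, which gives $|\zeta|\le1$ and $|1-\zeta^2|\le4/3$. Hence
$$|\zeta|'\le-2(\operatorname{Re}\kappa)|\zeta|+\frac1{3s}\qquad(s\ge s_1). \tag{9}$$

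For $0\le s\le S$, concavity also gives
$$2\int_s^S\operatorname{Re}\kappa\ge\sqrt2\int_s^S\sqrt V\ge\frac{2\sqrt{2\sigma}}3\,x\ge4.09x,\qquad x=1-(s/S)^{3/2}. \tag{10}$$
By (10) and (4), $2\int_{s_1}^S\operatorname{Re}\kappa\ge3.3$. For $s\ge S/3$ we have $x\le0.808$, and therefore $(1-x)^{-1}\le e^{2.05x}$. Integrating (9),
$$|\zeta(S)|\le e^{-3.3}+\frac29\int_0^{0.808}e^{-2.04x}dx\le0.13 .$$

Inequality (9) also shows that $\zeta\to0$ at infinity. Dividing it by $s$ and integrating over $[S,\infty)$, we find
$$\delta_0:=\int_S^\infty\frac{\kappa'}{2\kappa}\zeta,\qquad |\delta_0|\le\frac{0.13+1/3}{8pS}\le0.02 .$$

As $s\to\infty$, we have $\xi\sim\mu\Gamma(\mu)(z_0/2)^{-\mu}e^{\mu s}$. Since $ds=\kappa\,d\kappa/(\mu^2-\kappa^2)$,
$$\int_0^\infty(\mu-\kappa)\,ds=\mu-n-\mu\log\frac{2\mu}{\mu+n}.$$
Integrate the second equation in (8) from $S$ to $\infty$ and apply Stirling's formula. This gives
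$$\xi(S)=\sqrt{2\pi\kappa_S}\;e^{-n}(\mu+n)^\mu z_0^{-\mu}\exp\Big(\int_0^S\kappa+\mathcal S(\mu)+\delta_0\Big). \tag{11}$$

**Step 2: approximation of $W$.** For $s>0$ define
$$\Phi=\frac g{i\gamma}\sum_{j\ge0}a_je^{-2js},\qquad a_j=\prod_{l=0}^j\Big(1+\frac{4(l+1)(n-1-l)}{i\gamma}\Big)^{-1}.$$
Then $(n^2+iV)\Phi-\Phi''=g$. So $\omega'\Phi-\omega\Phi'$ is a primitive of $g\omega$ of the form described after (5), and it equals $W$. With $d=e^{-2S}$, this reads
$$W(S)=\frac{g(S)\xi(S)}{2iV_S}\,\mathcal R,\qquad 
\mathcal R=(1+\zeta(S))\Sigma+(1-\zeta(S))\frac D{\kappa_S}, \tag{12}$$
$$\Sigma=(1-d)\sum a_jd^j,\qquad D=(1-d)\sum(2j-c)a_jd^j .$$

We have $|a_j|\le1$, so $|\Sigma|\le1$. With $a_{-1}=1$,
$$|a_j-a_{j-1}|\le\frac4\gamma(j+1)|n-1-j|\le\frac{4j(j+1)+n^2}\gamma ,$$
and the term $n^2$ can be dropped when $n=1$. Summation by parts gives
$$|\Sigma-1|\le\frac2{V_S\sinh^2S}+\frac{n^2}{V_S}\mathbf 1_{n\ge2}\le0.107+\frac{n^2}{V_S}\mathbf 1_{n\ge2}.$$

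Under the probability weights $(1-d)d^j$, the variable $2j$ has mean at most $1/S$ and variance at most $1/S^2$. Also $1/(S|\kappa_S|)\le\sigma^{-1/2}\le0.231$. We distinguish three cases.

- If $n=2$, then $|\mathcal R-1|\le0.107+\frac16+0.13+1.13(0.231)<0.79$.
- If $n\ge3$, then $|D|^2\le\max(c^2,S^{-2})+S^{-2}$, and (4) gives $|D/\kappa_S|^2\le\frac1{12}+\frac1{6\pi}\le0.37^2$. So $|\mathcal R-1|\le0.107+\frac18+0.13+1.13(0.37)<0.79$.
- If $n=1$, then $|D-\Sigma|\le1/S$, and so
$$\Big|\frac{\mathcal R}{1+1/\kappa_S}-1\Big|\le0.107+0.13+1.13(0.231)<\tfrac12 .$$

**Step 3: the ratio $W/Z$.** The reflection formula and Stirling's formula give
$$-Z=\frac{\pi z_0^c\,e^{c+i\pi\mu_+}(\mu-c)^{\mu_-}(\mu+c)^{-\mu_+}}{i\sqrt{\mu^2-c^2}}\cdot\frac{e^{\mathcal S(\mu_-)-\mathcal S(\mu_+)}}{1-e^{2\pi i\mu_+}}.$$
Combine this with (11) and (12), using $z_0^{\mu+c}e^{i\pi\mu_+}=(\mu^2-n^2)^{\mu_+}$. The result is
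$$-\frac{W(S)}Z=\mathcal R\,\frac{\sqrt{\kappa_S(\mu^2-c^2)}}{\sqrt{2\pi}\,V_S}\exp\Big(\int_0^S(\kappa+c)+\mathcal K+\delta\Big),$$
where
$$\mathcal K=-n-c+\mu_-\log\frac{\mu+n}{\mu-c}+\mu_+\log\frac{\mu+c}{\mu-n}=\int_{-c}^n\frac{x(x+c)}{n^2-x^2+i\gamma}\,dx,$$
$$\delta=\delta_0+\mathcal S(\mu)+\mathcal S(\mu_+)-\mathcal S(\mu_-)+\log(1-e^{2\pi i\mu_+}).$$

We claim that $|\delta|\le0.245$.

- If $n=1$, then $\operatorname{Re}\mu\ge2$ and $\operatorname{Im}\mu\ge\sqrt3$. The numbers $\mu_+,\mu_-,\mu$ have arguments in $(0,\pi/3]$ and moduli at least $1,\sqrt3,\sqrt7$. So $|\delta|\le0.02+0.218+0.005$.
- If $n\ge2$, then $\gamma\ge12n(n-1)$ gives $\operatorname{Im}\mu\ge3$ and $c\le0.41\operatorname{Re}\mu$. The arguments again lie in $(0,\pi/3]$, and the moduli are at least $\frac32,\frac32,3$. The claim follows.

If $n=1$, then $\mathcal K=0$. If $n\ge2$, the odd part of the integrand on $[-c,c]$ cancels, leaving a nonnegative numerator. Using $\gamma\ge V_S/(2S)$ and (7), we get
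$$\operatorname{Re}\mathcal K\ge0,\qquad\operatorname{Im}\mathcal K\le0,\qquad|\mathcal K|\le\frac{2n^3}{3\gamma}\le\frac29nS\le0.1\sqrt\sigma .$$

Let $P=\sqrt{\kappa_S(\mu^2-c^2)}/(\sqrt{2\pi}V_S)$, multiplied by $1+1/\kappa_S$ when $n=1$. Write $\ell=-\log|P|$ and $\int_0^S\kappa=\tau_1+i\tau_2$. We have shown that $-W(S)/Z=e^{\mathcal L}$, with
$$\mathcal L=\tau_1+cS-\ell+i(\tau_2+\arg P)+\mathcal K+\mathcal E. \tag{13}$$
Here $|\mathcal E|\le1.81$ if $n\ge2$, and $|\mathcal E|\le0.94$ if $n=1$. Moreover $\arg P\in[\pi/3,3\pi/8]$ if $n\ge2$, and $\arg P\in[\pi/4,3\pi/8]$ if $n=1$.

We need two further bounds. First, by (10),
$$e^{2\ell}\le2\pi(1-d)\sqrt{V_S}\le4\pi\sqrt\sigma\le27\tau_1 . \tag{14}$$
Second, $\operatorname{Im}\kappa=V/(2\operatorname{Re}\kappa)\ge qV/V_S$ on $[0,S]$, so
$$\tau_1\ge\tau_2\ge q\max(S/2,\,S-1/2)\ge0.32\sqrt\sigma . \tag{15}$$

**Step 4: modulus and phase are incompatible.** We show that $\operatorname{dist}(\mathcal L,2\pi i\mathbb Z)\ge0.01$. Suppose not. After changing $\mathcal E$ by at most $0.01$, the right side of (13) equals $2\pi ik$ for an integer $k$. Now $|\mathcal E|\le1.82$ if $n\ge2$, and $|\mathcal E|\le0.95$ if $n=1$.

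*Case $n\ge2$.* The imaginary part of (13) is at least $0.22\sqrt{6\pi}+\pi/3-1.82>0$, so $k\ge1$. Subtracting the real part from the imaginary part gives
$$2\pi\le3\pi/8+\ell+1.82\sqrt2 ,$$
so $\ell\ge2.5$. By (14), the real part of (13) is then at least $e^{2\ell}/27-\ell-1.82>0$. This is a contradiction.

*Case $n=1$.* Again $k\ge1$, by (15). Hence
$$\tau_2\ge5.1-\operatorname{Im}\mathcal E\ge4.15,\qquad \tau_1-S=\ell-\operatorname{Re}\mathcal E. \tag{16}$$
By (15), $S/\tau_2\le h:=1/q+0.121$. Since $(\operatorname{Re}\kappa)^2=1+(\operatorname{Im}\kappa)^2$, Minkowski's inequality gives $\tau_1\ge\sqrt{S^2+\tau_2^2}$. Therefore $\tau_1-S\ge\eta\tau_2$, where $\eta=\sqrt{1+h^2}-h$. With (16) this yields
$$\ell\ge5.1\eta-0.95\sqrt{1+\eta^2}.$$
On the other hand, $V_S=2pq$ and $|\kappa_S+1|^2=2p(p+1)$, so
$$e^{2\ell}\le\frac{2\pi V_S|\kappa_S|}{|\kappa_S+1|^2}\le8.9\,q .$$

By (7), $q\ge1.69$. Applying the last two inequalities alternately gives the following lower bounds.

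| Round | $q\ge$ | $\eta\ge$ | $\ell\ge$ |
|---|---|---|---|
| 1 | 1.69 | 0.515 | 1.55 |
| 2 | 2.49 | 0.60 | 1.95 |
| 3 | 5.5 | 0.74 | 2.59 |

In the last round $h\le0.31$. So, by (14),
$$\tau_1-S\ge0.69\,\tau_1\ge0.69\,e^{2\ell}/27>\ell+0.95 ,$$
which contradicts (16).

It follows that $|1-e^{-\mathcal L}|$ is bounded below by a positive absolute constant, as is $|\mathcal R|$. We have $G(S)=W(S)(1-e^{-\mathcal L})$ and $|\xi(S)|\ge\rho(S)\sqrt{V_S}$. The lemma now follows from (12). ∎

Lemmas 1–4 show that $F$ has no zero on $i\mathbb R\setminus\{0\}$.

## 3. Proof of Theorem 2

Let $\mathcal V$ be the space of divergence-free fields in $H_0^1(\Omega)$, with the norm
$$\|v\|_\lambda^2=|\lambda|\|v\|_2^2+\|\nabla v\|_2^2.$$
Denote the dual norm by $\|\cdot\|_{\lambda,*}$. We view $\lambda+\mathcal A$ as a map $\mathcal V\to\mathcal V^*$, using bilinear pairings. It preserves angular Fourier modes.

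The term containing $\alpha$ in $\langle(\lambda+\mathcal A)v,\bar v\rangle$ has modulus at most $|\alpha|\|\nabla v\|_2\|v/r\|_2$. It vanishes on mode $0$. On mode $n$ we have $(|n|-1)\|v/r\|_2\le\|\nabla v\|_2$. Consequently, for $\operatorname{Re}\lambda\ge0$,
$$|\langle(\lambda+\mathcal A)v,\bar v\rangle|\ge\tfrac15\|v\|_\lambda^2\qquad\text{if }|\lambda|\ge4\alpha^2,\ \text{ or }n=0,\ \text{ or }|n|\ge2|\alpha|+1. \tag{17}$$

For the remaining modes, reflection and conjugation reduce us to $n\ge1$ and $\gamma=n\alpha>0$. Put
$$\Delta_n=\partial_r^2+r^{-1}\partial_r-n^2r^{-2},\qquad T=\lambda-\Delta_n+i\gamma r^{-2}.$$
In polar coordinates $(r,\vartheta)$, if $v=\nabla^\perp(\psi e^{in\vartheta})$ and $w=\nabla^\perp(\phi e^{-in\vartheta})$ belong to $\mathcal V$, then
$$\langle(\lambda+\mathcal A)v,w\rangle=-2\pi\int_1^\infty(\Delta_n\psi)(T\phi)\,r\,dr. \tag{18}$$

Suppose $F(\lambda)=0$, and set
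$$\psi(r)=r^n\int_1^rx^{1-n}k_\lambda\,dx-r^{-n}\int_1^rx^{1+n}k_\lambda\,dx.$$
Then $\psi(1)=\psi'(1)=0$ and $\Delta_n\psi=2nk_\lambda$. At infinity, $\psi$ is a multiple of $r^{-n}$ up to an exponentially small error. Since $Tk_\lambda=0$, (18) shows that $\lambda$ is an eigenvalue of $-\mathcal A$ for $\alpha=\gamma/n$.

Hence $F$ has no zero with $\operatorname{Re}\lambda\ge0$ and $|\lambda|\ge4\gamma^2$, by (17). For small $\gamma$ it has no zero with $\operatorname{Re}\lambda>0$, by [M].

For $|\arg z|\le\pi/4$ we have $|K_\mu(z)|\le C|z|^{-\operatorname{Re}\mu}$, and $\operatorname{Re}\mu>n$. By dominated convergence, $F$ extends to a jointly continuous function of $\gamma>0$ and $\operatorname{Re}\lambda\ge0$, with
$$F(0)=\frac1{\mu+n-2}\ne0.$$
By Section 2, $F$ therefore never vanishes on the imaginary axis. By the argument principle, the number of its zeros in the right half-plane does not depend on $\gamma$. That number is $0$. ∎

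## 4. The resolvent estimate

**Proposition 5.** For each $\alpha$ there is $M\ge1$ such that, for $\operatorname{Re}\lambda\ge0$, $\lambda\neq0$ and $v\in\mathcal V$,
$$\|v\|_\lambda\le M\|(\lambda+\mathcal A)v\|_{\lambda,*}.$$

*Proof.* By (17), only finitely many modes remain, with $|\lambda|\le4\alpha^2$. Fix one of them, with $n\ge1$ and $\gamma>0$. By Section 3, $|F|$ is bounded below on this half-disk. In this proof, $\|\cdot\|$ denotes the norm of $L^2(r\,dr)$, and
$$\mathcal N(\phi)=\|\Delta_n\phi\|+|\lambda|^{1/2}\big(\|\phi'\|+\|\phi/r\|\big).$$

**Step 1: the Dirichlet problem.** We claim that for $h\in L^2(r\,dr)$, the problem $T\phi=h$, $\phi(1)=0$ has a solution with
$$\|\phi/r^2\|+\mathcal N(\phi)+|\phi'(1)|\le C\|h\|. \tag{19}$$

Put $x=\log r$ and $\varphi=\phi/r$. In the variable $x$,
$$-\varphi''-2\varphi'+(n^2-1+i\gamma+\lambda e^{2x})\varphi=rh .$$
Let $Y_0=\|\phi/r^2\|$ and $Y_1$ be the $L^2(dx)$ norms of $\varphi$ and $\varphi'$. Testing with $\bar\varphi$ and taking real parts gives $Y_1^2\le\|h\|Y_0$.

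Next we use a sign-changing multiplier, as in [LZZ1]. If $\operatorname{Im}\lambda<0$, let $x_0$ be the zero of $\gamma+e^{2x}\operatorname{Im}\lambda$, and test with $\tanh(x_0-x)\bar\varphi$. The imaginary part gives
$$\frac\gamma2\int_{|x-x_0|\ge1}|\varphi|^2dx\le(\|h\|+3Y_1)Y_0 .$$
The integral over $|x-x_0|<1$ is at most $4Y_0Y_1$. If $\operatorname{Im}\lambda\ge0$, testing with $\bar\varphi$ controls the whole integral directly. In both cases $Y_0\le C\|h\|$.

It follows that $\|(\lambda-\Delta_n)\phi\|\le C\|h\|$. Since
$$|\lambda|^2\|\phi\|^2+\|\Delta_n\phi\|^2\le\|(\lambda-\Delta_n)\phi\|^2,$$
interpolation and the trace inequality give (19). Existence follows by the method of continuity, starting from large positive $\lambda$.

**Step 2: a corrector.** We construct $\Psi$ with
$$T\Psi=r^{-n},\qquad\Psi(1)=0,\qquad\mathcal N(\Psi)\le C.$$
For $n\ge2$ this is Step 1. For $n=1$ the right side is not in $L^2(r\,dr)$, so we first subtract an explicit profile.

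Let $R=\max(1,|\lambda|^{-1/2})$, so that $1\le|\lambda|R^2\le C$. Let $\chi$ be a smooth cutoff at scale $R$, equal to $1$ for $r\le2R$ and to $0$ for $r\ge3R$. Put
$$\Psi_0=\frac{\chi\,(r-r^{-1})}{i\gamma}+\frac{1-\chi}{\lambda r}.$$
Since $\Delta_1$ annihilates $r$ and $r^{-1}$, we have $\mathcal N(\Psi_0)\le C$. Moreover,
$$T\Psi_0-r^{-1}=-\Delta_1\Psi_0+\frac{\lambda\chi\,(r-r^{-1})}{i\gamma}-\frac\chi{r^3}+\frac{i\gamma(1-\chi)}{\lambda r^3}$$
has norm at most $C$. Step 1 removes this remainder.

For every $n$, Green's identity with $k_\lambda$ gives $\Psi'(1)=F(\lambda)$.

**Step 3: duality.** By density, take $v=\nabla^\perp(\psi e^{in\vartheta})$ with $\psi\in C_c^\infty(1,\infty)$. Put $\varpi=\Delta_n\psi$ and $f=(\lambda+\mathcal A)v$. Note that $\int\varpi\,r^{-n}\,r\,dr=0$.

Let $\phi_1$ be the solution from Step 1 with $h=\bar\varpi$, and set
$$\phi=\phi_1-\frac{\phi_1'(1)}{F(\lambda)}\Psi .$$
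Then $\phi(1)=\phi'(1)=0$ and $\mathcal N(\phi)\le C\|\varpi\|$, so $\phi$ is admissible in (18). Since $T\phi-\bar\varpi$ is a multiple of $r^{-n}$, we obtain
$$\|\nabla v\|_2=\sqrt{2\pi}\,\|\varpi\|\le C\|f\|_{\lambda,*}.$$

Finally, use (18) with $\phi=(1-\chi)\bar\psi$. This function satisfies $\|\phi/r^2\|+\mathcal N(\phi)\le C\|v\|_\lambda$, so
$$\Big|\lambda\int\varpi(1-\chi)\bar\psi\,r\,dr\Big|\le C\big(\|f\|_{\lambda,*}+\|\varpi\|\big)\|v\|_\lambda .$$
We also have
$$\Big|\lambda\int\varpi\chi\bar\psi\,r\,dr\Big|\le3|\lambda|R\,\|\varpi\|\,\|\psi/r\|\le C\|\varpi\|\,\|v\|_\lambda .$$
Adding these gives $|\lambda|\|v\|_2^2\le C\|f\|_{\lambda,*}\|v\|_\lambda$, which completes the proof. ∎

## 5. Proof of Theorem 1

**Part (a).** By Proposition 5 and the method of continuity, $\lambda+\mathcal A:\mathcal V\to\mathcal V^*$ is invertible for $\operatorname{Re}\lambda\ge0$, $\lambda\ne0$. A Neumann series extends invertibility and the estimate, with constant $2M$, to the sector $|\arg\lambda|\le\pi/2+1/(2M)$.

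We have $\|f\|_{\lambda,*}\le|\lambda|^{-1/2}\|f\|_2$ and $\|\mathbb P\operatorname{div}Q\|_{\lambda,*}\le\|Q\|_2$. The Dunford integral therefore gives (a), and also
$$\|e^{-t\mathcal A}\mathbb P\operatorname{div}Q\|_2+t^{1/2}\|\nabla e^{-t\mathcal A}\mathbb P\operatorname{div}Q\|_2\le Ct^{-1/2}\|Q\|_2. \tag{20}$$
The constants are bounded by a fixed power of $2M$.

**Part (b).** We use Kato's fixed point scheme [K]. Let $\mathcal X$ be the space of $v\in C((0,\infty);L^4)$ for which $t^{1/4}\|v(t)\|_4$ tends to $0$ as $t\to0$ and as $t\to\infty$. Its norm is $\sup_t t^{1/4}\|v(t)\|_4$.

By (a) and Ladyzhenskaya's inequality, $t^{1/4}\|e^{-t\mathcal A}v_0\|_4\le C\|v_0\|_2$. A smooth compactly supported solenoidal field is a divergence, since $v_i=\sum_j\partial_j(x_iv_j)$. So (20) and density show that $e^{-t\mathcal A}v_0$ lies in $\mathcal X$ and tends to $0$ in $L^2$.

By (20), the bilinear map
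$$\mathcal B(v,w)(t)=\int_0^te^{-(t-s)\mathcal A}\mathbb P\operatorname{div}(v\otimes w)(s)\,ds$$
satisfies, for $p=2$ and $p=4$,
$$\|\mathcal B(v,w)(t)\|_p\le C\int_0^t(t-s)^{-1+1/p}\|v(s)\|_4\|w(s)\|_4\,ds .$$
Substitute $s=tx$ and use dominated convergence. This shows that $\mathcal B$ maps $\mathcal X\times\mathcal X$ boundedly into $\mathcal X$, and also into the continuous $L^2_\sigma$-valued functions vanishing at $0$ and $\infty$.

If $\|v_0\|_2$ is small, the map $v\mapsto e^{-t\mathcal A}v_0-\mathcal B(v,v)$ is thus a contraction on a small ball of $\mathcal X$. Its fixed point satisfies (b).

**Part (c).** We may assume $\alpha\ge7$. Here $C$ denotes absolute constants. We first show that
$$|F(\lambda)|\ge\alpha^{-C}\qquad\text{for }1\le n\le2\alpha+1,\quad\gamma=n\alpha,\quad\lambda\in i\mathbb R,\quad0<|\lambda|\le4\alpha^2. \tag{21}$$

Use the notation of Section 2, with $\omega$ and $g$ rescaled so that $\rho(S)=g(S)=1$. On $[S-1,S]$ we have $\rho\le1$ and $|V|+|V'|\le C\alpha^2$. By the equation and interpolation, $|\omega^{(j)}|\le C\alpha^j$ there for $j\le3$.

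So there is $h=1/(C\alpha)$ such that, on $[S-h,S]$, we have $\rho,g\ge\frac12$ and $|m|\le C\alpha$, and $\theta$ varies by less than $\pi$. Also $|V(s)|\ge\min(1,|s|)$ for all $s$. There are four cases.

1. *$\operatorname{Im}\lambda>0$ or $S\le0$.* Then $|J|\ge h^2/C$ on $[S-h/2,S]$, and Lemma 1 gives $|F|\ge h^4/C$.

2. *$0<S\le h_1$, where $h_1$ is a sufficiently small multiple of $h^4$.* The function $f=G/(g\omega)$ satisfies $f'=1-(m+c)f$. Hence $|f(0)|\le2|f(S)|+2S$. Case 1 bounds $|f(0)|$ from below, so $|F|=|f(S)|\ge h^4/C$.

3. *$S\ge h_1$ and (A) holds.* The interval $I=[S-h_1/2,S]$ lies in $[s_0,S]$. On $I$ we have $V\ge h_1/2$ and $y''-n^2y=V\operatorname{Re}(e^{-i\beta}\omega)$. Thus $\sup_I(|y|+|y''|)\ge\alpha^{-C}$. For $0<\epsilon\le|I|$, interpolation gives
$$\sup_I(|y|+|y''|)\le C\Big(\epsilon^{-3}\int_Iy+\epsilon\alpha^3\Big).$$
Taking $\epsilon$ to be a large negative power of $\alpha$ gives $\int_Iy\ge\alpha^{-C}$. Then (21) follows from (A).

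4. *(B) holds.* Since $\gamma\ge7>4\sqrt3$, Lemma 4 gives $|F|\ge c_0\gamma^{-1/2}$.

This proves (21).

For $\alpha\ge1$, every constant in Section 4 is polynomially bounded in $\alpha$ and $1/|F(\lambda)|$. So Proposition 5 holds on the imaginary axis with $M\le\alpha^C$.

Let $\mathcal G=(\lambda+\mathcal A)^{-1}$. By Proposition 5, the four operator-valued functions
$$\lambda\mathcal G,\qquad\lambda^{1/2}\nabla\mathcal G,\qquad\lambda^{1/2}\mathcal G\,\mathbb P\operatorname{div},\qquad\nabla\mathcal G\,\mathbb P\operatorname{div}$$
are bounded and holomorphic in the right half-plane. The Phragmén–Lindelöf principle extends the bound $\alpha^C$ from the axis to the half-plane. The constants in (a) and (b) depend polynomially on $M$, so (c) follows. ∎

## 6. A question from [LZZ1]

Question Q1 of [LZZ1] concerns the Dirichlet operator
$$\mathcal T=-\nu\big(\partial_r^2-(k^2-\tfrac14)r^{-2}\big)+ikBr^{-2}\quad\text{on }L^2(1,\infty).$$
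It asks for an estimate that includes $\|e^{\delta t/r^2}e^{-t\mathcal T}f\|\le C\|f\|$ for all $t>0$ and some $\delta>0$. The answer is no.

Suppose the bound holds. Since $\mathcal T$ equals its transpose, $\|e^{-t\mathcal T}f\|\le Ce^{-\delta t/4}\|f\|$ for every $f$ supported in $[1,2]$. The Laplace transform $w_\lambda$ of $e^{-t\mathcal T}f$ is then holomorphic in $\operatorname{Re}\lambda>-\delta/4$, with values in $L^2$, and solves $(\lambda+\mathcal T)w_\lambda=f$.

For real $\lambda<0$, Bessel's equation has no nonzero solution in $L^2(2,\infty)$. So $w_\lambda$ vanishes on $r>2$ for these $\lambda$, and by analyticity so does $w_1$. Let $y\ne0$ solve the differential equation $(1+\mathcal T)y=0$ with $y(1)=0$. Green's identity gives $\int fy=0$. This is false for $f=\bar y\,\mathbf 1_{[1,2]}$.
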